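# Zero in the spectrum: true for 2-complexes, false for Euclidean space

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Call a complex or a complete Riemannian manifold *invisible* if its Laplacians $\Delta_k=dd^*+d^*d$ on square-summable cochains, or square-integrable forms, are invertible in every degree. The zero-in-the-spectrum question of Gromov [G] and Lott [Lo] asks which classes of spaces contain no invisible member.

**Previous results.**

* Graphs and complete surfaces are never invisible [Lo]. Neither are universal covers of closed aspherical manifolds of dimension at most 3, or of those whose group satisfies the strong Novikov conjecture; see [Lü, Ch. 12] and [KKL, §11].
* Farber and Weinberger [FW] constructed a finite 3-complex, and closed manifolds of each dimension $n\ge6$, with invisible universal cover; see also [HRS]. These covers are not contractible.
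* Sauer and Thumann [ST] found contractible examples, coming from groups of type $F_\infty$. These are infinite-dimensional.

To my knowledge the question has remained open for 2-complexes and 4-manifolds, both studied in [Lo, §5], and for contractible spaces of finite dimension. We settle it for 2-complexes, for uniformly contractible complexes, for contractible manifolds of high dimension, and for non-aspherical closed 4-manifolds.

**Theorem A.** *The universal cover of a finite connected 2-complex is never invisible. More precisely, let $G$ act properly and cocompactly on a simply connected 2-complex $X$, and suppose that $\Delta_2$ is invertible. Then $b_1^{(2)}(G)>0$ or $G$ is virtually cyclic (possibly finite). If the action is free, then $\chi(X/G)<0$ unless $X/G$ is homotopy equivalent to a point or a circle.*

For infinite $G$, the $\ell^2$ Euler formula gives only $\chi\le0$, so the content lies in the case $\chi=0$. Since $b_1^{(2)}(G)>0$ forces nonamenability, Theorem A also proves a conjecture of Hua, Lin, Wang and Zhang [HLWZ, Conjecture 1.4]: for a group that is not virtually cyclic, a positive face gap ($\Delta_2\ge\varepsilon$) on a Cayley complex implies a positive vertex gap.

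A complex is *uniformly contractible* if for each $r$ there is $R$ such that every $r$-ball contracts in the concentric $R$-ball. It is *uniformly simply connected* if it is connected and the same holds for loops in $r$-balls.

**Theorem B.**

1. *A uniformly simply connected simplicial 2-complex of bounded degree is never invisible.*
2. *There is an invisible, uniformly contractible simplicial 3-complex of bounded degree.*

**Theorem C.**

1. *For every $n\ge8$, $\mathbb R^n$ carries an invisible complete Riemannian metric of bounded geometry.*
2. *A closed 4-manifold with invisible universal cover is aspherical.*
3. *Some closed 5-manifold has invisible universal cover.*

By C(2), Lott's question for closed 4-manifolds is equivalent to Gromov's aspherical conjecture in that dimension. In particular, the answer is positive for every closed oriented 4-manifold whose group satisfies the strong Novikov conjecture. Part C(3) is a small modification of [FW].

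The method also applies to the question, attributed to Hopf, whether $H^2(G;\mathbb ZG)$ is free abelian for every finitely presented $G$. This is known for groups semistable at infinity [GM]. The following case appears to be new, even for linear groups.

**Theorem D.** *If $G$ is finitely presented, residually finite and has property (T), then $H^2(G;\mathbb ZG)$ is free abelian.*

Gromov's conjecture for closed aspherical manifolds is not decided here. Neither is the existence of invisible universal covers of finite aspherical complexes of dimension at least 3.

**Method.** As in Bader and Nowak [BN], vanishing of cohomology is expressed as an inequality $\Delta\ge\varepsilon$, which can be transported from one setting to another. We transport it to limits of complexes and, using their criterion in the proof of Theorem D, to finite covers. The new ingredient is to apply degree-one vanishing to a *circle-valued* function, which turns an $\ell^2$ primitive into a finitely supported integral one. Bader and Sauer [BS2] pass from real to integral primitives in the same degree for $\ell^1$ norms on finite complexes, using total unimodularity.

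One dimension higher, torsion allows a cell to be spread thinly, and this yields B(2). The construction is in the spirit of Pontryagin surfaces. Torsion plays a similar role in Zung's expanding rational homology spheres [Z].

## 2. Integral primitives

In Sections 2 and 3, $X$ is connected. It is either a simplicial complex of bounded degree, or a CW complex with a proper cocompact action whose 2-cells are attached along edge loops. Distances are measured in the 1-skeleton. We write $C^*_c$ for finitely supported cochains, and $\ell^2$-cohomology is unreduced.

We use the following fact from [BN, §3].

> $\Delta_k$ is invertible if and only if $\Delta_k\ge\varepsilon$ for some $\varepsilon>0$, if and only if $\ell^2H^k=0$ and $d_k$ has closed range.

Thus $X$ is invisible exactly when its $\ell^2$ cochain complex, or equivalently its $\ell^2$ chain complex, is exact. By density, $\Delta_k\ge\varepsilon$ is equivalent to
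$$\|d\varphi\|^2+\|d^*\varphi\|^2\ge\varepsilon\|\varphi\|^2\qquad\text{for all }\varphi\in C^k_c. \tag{1}$$

Consider the following condition.

**(D)** For every function $u:X^{(0)}\to\mathbb C$ with $du\in\ell^2$, there is a constant $z$ such that $u-z$ tends to zero at infinity.

**Lemma 1.** *Condition (D) holds in each of these cases:*

* *(a) $\Delta_1$ is invertible.*
* *(b) $X$ is simply connected, $G$ acts properly and cocompactly on $X$, $b_1^{(2)}(G)=0$, and $G$ is not virtually $\mathbb Z^m$ with $m\le2$.*

*Proof.* (a) The $\ell^2$ cocycle $du$ equals $dv$ for some $v\in\ell^2$, and $u-v$ is constant.

(b) By Varopoulos's theorem, the groups virtually $\mathbb Z^m$ with $m\le 2$ are the only finitely generated recurrent groups; see [W, §§3, 5]. So the 1-skeleton of $X$ is transient. This means that $|v(x)|\le C\|dv\|_2$ for all finitely supported $v$, and by cocompactness $C$ is independent of $x$.

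Reduced $\ell^2H^1$ vanishes, so $du=\lim dv_n$ in $\ell^2$ with each $v_n$ finitely supported. The $v_n$ converge uniformly to a function $v$ that tends to zero at infinity, and $dv=du$. ∎

**Proposition 2.** *Suppose that $H_1(X;\mathbb Z)=0$ and that (D) holds.*

* *(a) $H^1_c(X;\mathbb Z)=H^1_c(X;\mathbb R)=0$.*
* *(b) If $c\in C^2_c(X;\mathbb Z)$ and $c=d\alpha$ with $\alpha\in\ell^2$, then $c=d\beta$ for some $\beta\in C^1_c(X;\mathbb Z)$.*

*Proof.* (a) A finitely supported 1-cocycle equals $du$ for some function $u$. Deleting finitely many edges leaves finitely many components, so $u$ takes finitely many values. By (D), $u$ is constant outside a finite set.

(b) We may take $\alpha$ real. Every integral 1-cycle is $\partial s$ for an integral 2-chain $s$, and $\alpha(\partial s)=c(s)\in\mathbb Z$. Integrating $\alpha$ along paths therefore defines
$$\theta:X^{(0)}\to\mathbb R/\mathbb Z,\qquad d\theta=\alpha \bmod \mathbb Z.$$
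The function $u=e^{2\pi i\theta}$ satisfies $|du|\le2\pi|\alpha|$ on every edge, so $du\in\ell^2$. By (D), after adding a constant, $\theta$ tends to $0$ at infinity.

Let $f$ be the lift of $\theta$ to $(-\frac12,\frac12]$, and put $\beta=\alpha-df$. Then $\beta$ is integer valued and $d\beta=c$. Both $\alpha$ and $df$ tend to zero at infinity, so $\beta$ has finite support. ∎

## 3. Two-dimensional complexes

Write $\delta_\sigma$ for the indicator cochain of an oriented cell $\sigma$.

**Lemma 3.** *An infinite 2-complex $X$ cannot satisfy both of the following.*

* *(i) There is $r$ such that, for every 2-cell $\sigma$, we have $\delta_\sigma=d\beta_\sigma$ with $\beta_\sigma$ supported within distance $r$ of $\sigma$.*
* *(ii) For each $r$ there is $r'$ such that every real 1-cocycle supported in a ball $B(x,r)$ equals $dv$ with $v$ supported in $B(x,r')$.*

*Proof.* Suppose both hold. Define $s:C^2_c\to C^1_c$ by $s\delta_\sigma=\beta_\sigma$, so that $ds=1$. For each edge $e$, the cochain $\delta_e-sd\delta_e$ is a cocycle supported uniformly close to $e$. By (ii) it equals $dv_e$, with $v_e$ supported uniformly close to $e$.

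Put $t\delta_e=v_e$. Then $dt=1-sd$, so $dtd=d$ on $C^0_c$. Since $X$ is infinite, $d$ is injective on $C_c^0$, and hence $td=1$.

Apply this to the indicator function of a very large ball centred at $x$. Its coboundary is supported far from $x$, so $td$ sends it to a function vanishing at $x$. This is a contradiction. ∎

**Proof of Theorem A.** Since $\Delta_2=d_1d_1^*$ is invertible, $d_1$ is onto the $\ell^2$ 2-cochains and $\partial_2$ is injective. In particular $H_2(X)=0$, so $X$ is contractible.

First, $G$ is not virtually $\mathbb Z^2$. Otherwise $X/\mathbb Z^2$ is homotopy equivalent to a torus and carries a nonzero 2-cycle. Lift this cycle and truncate it to an $n\times n$ block of fundamental domains. The resulting chain $z_n$ has $\|z_n\|^2\asymp n^2$ and $\|\partial z_n\|^2=O(n)$, contradicting (1).

Now suppose that $b_1^{(2)}(G)=0$ and $G$ is not virtually cyclic. Lemma 1(b) gives (D). By Proposition 2, every $\delta_\sigma$ and every finitely supported 1-cocycle has a finitely supported primitive. There are finitely many orbits of cells, and the cocycles supported in a given ball form a finite-dimensional space. Hence (i) and (ii) hold, contradicting Lemma 3.

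So either $b_1^{(2)}(G)>0$, in which case $\ker\Delta_1\neq0$, or $G$ is virtually cyclic, in which case $0\in\operatorname{spec}\Delta_0$. In both cases $X$ is not invisible.

If the action is free, then $X/G$ is aspherical and $G$ is torsion free. In the first case $\chi(X/G)=-b_1^{(2)}(G)<0$. In the second, $G$ is trivial or infinite cyclic. ∎

**Proof of Theorem B(1).** Suppose $X$ is invisible. Then $X$ is infinite and satisfies (1) for some $\varepsilon$ and $k=0,1,2$.

Let $\mathcal C$ be the set of isomorphism classes of pointed connected simplicial complexes $(Y,y)$ of dimension at most 2 that have the same degree bound as $X$, are uniformly simply connected with the same function $R(r)$, and satisfy (1) with the same $\varepsilon$. Give $\mathcal C$ the usual topology, in which two complexes are close if large balls about their base points are isomorphic. All the defining conditions can be checked on finite balls, so $\mathcal C$ is compact.

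Lemma 1(a) and Proposition 2 apply to every $(Y,y)\in\mathcal C$. So for some $r$, each triangle $\sigma$ containing $y$ has a primitive of $\delta_\sigma$ supported in $B(y,r)$. For fixed $r$ this is an open condition on $\mathcal C$, so a single $r$ works throughout $\mathcal C$. Varying the base point of $X$ gives (i).

The same argument, applied to the finite-dimensional space of 1-cocycles supported in $B(y,r)$, gives (ii). This contradicts Lemma 3. ∎

## 4. A uniformly contractible invisible complex

In this section chains have real coefficients and the $\ell^2$ norm.

### Carriers

Let $Y$ be a simplicial complex of bounded degree. An *$L$-model* of $Y$ is a simplicial complex $Z$ that is a union of subcomplexes $Z_\sigma$, indexed by the simplices of $Y$, such that:

* $Z_\sigma\cap Z_{\sigma'}=Z_{\sigma\cap\sigma'}$, where $Z_\emptyset=\emptyset$;
* each $Z_\sigma$ has at most $L$ simplices and has the real homology of a point.

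A *projection* is a simplicial map $p:Z\to Y$ with $p(Z_\sigma)\subset\sigma$. A *section* is an augmentation-preserving chain map $\tau:C_*(Y)\to C_*(Z)$ with $\tau\sigma\in C_*(Z_\sigma)$.

**Lemma 4.** *Projections and bounded sections exist. For any such $p$ and $\tau$,*
$$p\tau=1,\qquad 1-\tau p=\partial h+h\partial,$$
*where $\|p\|$ and $\|h\|$ are bounded in terms of $L$, $\|\tau\|$ and the degree bound of $Y$. In particular, $Z$ is invisible if and only if $Y$ is.*

*Proof.* Each simplex $\rho$ of $Z$ lies in $Z_\sigma$ for a smallest simplex $\sigma=\sigma(\rho)$. Sending each vertex $z$ to a vertex of $\sigma(z)$ defines a projection. There are finitely many complexes with at most $L$ simplices, so reduced cycles in the $Z_\sigma$ have fillings with a uniform linear norm bound. Filling inductively gives a section.

The chain $p\tau\sigma$ is a multiple of $\sigma$, and induction on dimension shows that the multiple is 1. Define $h\rho$ inductively as the least-norm filling of $\rho-\tau p\rho-h\partial\rho$ in $Z_{\sigma(\rho)}$.

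The matrices constructed here have bounded entries and boundedly many nonzero entries in each row and column. This bounds their norms. ∎

### Spreading a 2-complex

**Proposition 5.** *For all $D$ and $\eta>0$ there is $L$ with the following property. Every finite simplicial complex $Y$ of dimension at most 2 and degree at most $D$ has an $L$-model $Z$, of dimension at most 2 and degree at most $20$, with a section satisfying $\|\tau\|\le\eta$.*

*Proof.* Below, $C$ denotes constants that depend only on $D$.

*Step 1: a graph of degree at most 3.* For each vertex $v$ of $Y$, take a path $P_v$ with one vertex $(v,\sigma)$ for each simplex $\sigma\ni v$. Order the path so that each triangle lies between its two edges at $v$. This is possible: order the edges first, then insert the triangles. For each edge $e=vw$, join $(v,e)$ to $(w,e)$ by an edge $\hat e$. Call the resulting graph $\Gamma$.

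Let $\Gamma_\sigma$ be the union of the $P_v$ with $v\in\sigma$ and the $\hat e$ with $e\subset\sigma$. It is a tree if $\dim\sigma\le1$. If $\sigma$ is a triangle, it is connected and contains a unique cycle $\gamma_\sigma$. Choose a vertex $v$ of each triangle $\sigma$ and put $x_\sigma=(v,\sigma)$. These points are distinct, and $x_\sigma\in\gamma_\sigma$.

Define a chain map $j$ from the 1-skeleton of $Y$ to $\Gamma$ as follows. Put $j(v)=(v,v)$, and let $j(e)$ be the path in $\Gamma_e$ between the images of the endpoints of $e$. With the appropriate orientation, $j(\partial\sigma)=\gamma_\sigma$.

*Step 2: the complex.* Colour the triangles of $Y$ by residues modulo some $m=m(D)$, so that triangles sharing a vertex have different colours. Let $M$ be a large integer, and let $I$ be the path with vertices $1,\dots,mM$. Let $I_\sigma$ consist of the $M$ vertices of $I$ congruent to the colour of $\sigma$. Triangulate $\Gamma\times I$ by adding one diagonal to each square. The degree is then at most 11.

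For each triangle $\sigma$, define an edge loop $w_\sigma$. It goes up $\{x_\sigma\}\times I$, runs once around $\gamma_\sigma\times\{l\}$ on reaching each $l\in I_\sigma$, and then returns straight down. Cycles of the same colour are disjoint, so all these loops together visit each vertex at most four times.

Attach a disc $Q_\sigma$ along $w_\sigma$, triangulated as follows. If $w_\sigma$ has successive vertices $a_1,\dots,a_n$, add new vertices $b_1,\dots,b_n$ and the triangles $a_ia_{i+1}b_i$ and $a_{i+1}b_ib_{i+1}$, with indices modulo $n$. Triangulate the polygon $b_1\cdots b_n$ in a zigzag. The result $Z$ is a simplicial complex of degree at most $11+2\cdot4<20$. Each $Q_\sigma$ has at most $3n\le CM$ triangles.

Let $Z_\sigma$ be $\Gamma_\sigma\times I$, together with $Q_\sigma$ if $\sigma$ is a triangle. For vertices and edges, $Z_\sigma$ is contractible. For triangles, it is homotopy equivalent to a circle with a disc attached by degree $M$, which has the real homology of a point. So $Z$ is a $CM$-model of $Y$.

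*Step 3: the section.* Let $\mu$ and $\mu_\sigma$ be the uniform probability measures on the vertices of $I$ and on $I_\sigma$, viewed as 0-chains. Let $\nu_\sigma$ be the 1-chain on $I$ with $\partial\nu_\sigma=\mu_\sigma-\mu$. Both measures give mass $1/M$ to each block of $m$ consecutive vertices. Hence the coefficients of $\nu_\sigma$ have absolute value at most $1/M$.

Define
$$\tau\sigma=j(\sigma)\times\mu\quad(\dim\sigma\le1),\qquad \tau\sigma=\tfrac1M[Q_\sigma]+\gamma_\sigma\times\nu_\sigma\quad(\dim\sigma=2).$$
For a triangle $\sigma$,
$$\partial\tau\sigma=\gamma_\sigma\times\mu_\sigma-\gamma_\sigma\times(\mu_\sigma-\mu)=\gamma_\sigma\times\mu=\tau\partial\sigma .$$
So $\tau$ is a section.

Each $\tau\sigma$ has at most $CM$ nonzero coefficients, all of absolute value at most $1/M$. Each simplex of $Z$ lies in at most $C$ of the $Z_\sigma$. Hence $\|\tau\|\le C/\sqrt M$, which is at most $\eta$ for large $M$. ∎

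### Proof of Theorem B(2)

**The tower.** Let $Z_0$ be a point. Suppose $Z_k$ is finite, of dimension at most 2 and degree at most 20. Let $Y_k$ be its third barycentric subdivision. Then $Y_k$ has uniformly bounded degree and is a model of $Z_k$. The subdivision operator $S$ is a section, with $\|S\|\le\sqrt{216}<15$.

Define $\lambda:Y_k\to Z_k$ by sending each vertex to a vertex of $Z_k$ at which its barycentric coordinate is largest, hence at least $1/3$. Coordinates of adjacent vertices of $Y_k$ differ by at most $(2/3)^3<1/3$. Therefore $\lambda$ maps the ball $B(x,1)$ into the smallest simplex of $Z_k$ containing $x$. In particular, $\lambda$ is a projection.

Apply Proposition 5 to $Y_k$ with $\eta=1/30$. This gives $Z_{k+1}$, a projection $p$ and a section $\tau$. Put
$$q=\lambda p:Z_{k+1}\to Z_k,\qquad T=\tau S:C_*(Z_k)\to C_*(Z_{k+1}).$$
By Lemma 4, the following hold with bounds independent of $k$.

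* **(a)** $\|T\|\le\frac12$, $qT=1$, and $Tq$ is boundedly chain homotopic to $1$.
* **(b)** The fibres of $q$ have bounded size, and $q$ maps each ball of radius 1 into a simplex. Consequently $q$ maps balls of radius $2^i$ into balls of radius $2^{i-1}$ for $i\ge1$.

**The telescope.** Order the vertices of $Z_{k+1}$. Let $E_k$ be the simplicial mapping cylinder of $q$. It consists of $Z_k$ and the simplices $A\cup q(B)$, where $A$ and $B$ are possibly empty subsets of one simplex of $Z_{k+1}$, and $a\le b$ for all $a\in A$, $b\in B$. It contains $Z_{k+1}$ and has dimension at most 3.

Move the vertices $v$ of $Z_{k+1}$ to $q(v)$ one at a time, in decreasing order. This gives a sequence of simplicial self-maps of $E_k$ in which consecutive maps are contiguous. It therefore defines a deformation retraction onto $Z_k$, ending in a simplicial retraction $r_k$ that extends $q$. Each simplex is affected at most three times. So the tracks have uniformly bounded length, and the associated chain homotopy has uniformly bounded norm.

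Let $X=\bigcup_{k\ge0}E_k$, where $E_{k-1}\cap E_k=Z_k$. It is contractible and has dimension at most 3. By (b), it has bounded degree.

**Uniform contractibility.** A ball of radius $r\ge1$ lies in a union $E_a\cup\dots\cup E_b$ with $b-a\le2r+1$. The successive retractions move it into a ball of radius $r$ in $Z_a$. By (b), at most $\lceil\log_2r\rceil+1$ further retractions move it into a simplex, or into the point $Z_0$. All tracks have length $O(r)$, so $X$ is uniformly contractible.

**Invisibility.** With Hilbert direct sums, there is an exact Mayer–Vietoris sequence of chain complexes
$$0\to\bigoplus_{k\ge1}C_*(Z_k)\xrightarrow{\ J\ }\bigoplus_{k\ge0}C_*(E_k)\to\ell^2C_*(X)\to0 .$$
Here $J$ sends a chain in $Z_k$ to its copy in $E_{k-1}$ minus its copy in $E_k$. The maps
$$R=\bigoplus r_k:\ \bigoplus_{k\ge0}C_*(E_k)\to\bigoplus_{k\ge0}C_*(Z_k),\qquad T:\ \bigoplus_{k\ge0}C_*(Z_k)\to\bigoplus_{k\ge1}C_*(Z_k)$$
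are bounded chain homotopy equivalences. By (a),
$$RJT=qT-T=1-T,$$
and this operator is invertible because $\|T\|\le\frac12$. So $J$ induces an isomorphism on homology, and $\ell^2C_*(X)$ is exact. ∎

## 5. Manifolds

We use the de Rham theorem for unreduced $L^2$-cohomology [GKS], together with its bi-Lipschitz invariance. If a complete Riemannian manifold is bi-Lipschitz homeomorphic to a simplicial complex of bounded degree, then its $L^2$-cohomology is the $\ell^2$-cohomology of the complex. By [Lo, §2], one is then invisible if and only if the other is.

**Lemma 6.** *If an oriented PL $n$-manifold $N$ with a triangulation of bounded degree is invisible, then so is $\partial N$.*

*Proof.* The dual cell decomposition gives $\ell^2H_k(N,\partial N)\cong\ell^2H^{n-k}(N)=0$. Now use the long exact sequence of the pair. ∎

**Proof of Theorem C(1).** Let $X$ be the complex of Theorem B(2). We thicken it using only finitely many local models.

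*Thickening.* Colour the vertices of $X$ with finitely many colours, so that distinct vertices at distance at most 3 have different colours. This defines a simplicial map $c:X\to\Sigma$, where $\Sigma$ is the 3-skeleton of the simplex on the set of colours.

Embed $\Sigma$ linearly in $\mathbb R^7$. Choose a triangulation of $\mathbb R^7$ in which each simplex of $\Sigma$ is a subcomplex, and let $\mathcal T$ be its barycentric subdivision. For a subcomplex $A\subset\Sigma$, let $f_A$ be the piecewise linear function equal to 1 at the vertices of $\mathcal T$ in $A$ and to 0 at the other vertices. The vertices of a simplex of $\mathcal T$ form a flag, and those lying in $A$ form an initial segment of it. Hence
$$f_{A\cap B}=\min(f_A,f_B),\qquad f_{A\cup B}=\max(f_A,f_B).$$

For each simplex $\sigma$ of $X$, take a copy $U_\sigma$ of $\{f_{c(\sigma)}>0\}$. Glue $U_\sigma$ to $U_{\sigma'}$ along $U_{\sigma\cap\sigma'}$. Any two of these sets are either disjoint or have a union that embeds in $\mathbb R^7$. The result is therefore a flat oriented manifold $U$.

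Let $f:U\to(0,1]$ be the maximum of the functions $f_{c(\sigma)}$, each extended by zero outside $U_\sigma$. On $U_\sigma$ it equals $f_A$, where $A$ is the image of the union of the simplices meeting $\sigma$. So $N=\{f\ge\frac12\}$ is locally a regular neighbourhood of a subcomplex of $\Sigma$. It is a PL manifold with boundary and has finitely many local models.

The contractible sets $N_\sigma=\{f_{c(\sigma)}\ge\frac12\}\subset U_\sigma$, triangulated compatibly in $\mathbb R^7$, make $N$ a model of $X$. By Lemmas 4 and 6, $N$ and $\partial N$ are invisible. Tensoring a bounded chain contraction with the identity shows that $\partial N\times[0,\infty)$ is invisible. By Mayer–Vietoris, so is
$$V=N\cup\big(\partial N\times[0,\infty)\big).$$
Moreover $V\simeq X$ is contractible.

*Smoothing.* Within its simplex of $\mathcal T$, a point with $f=t\in(0,1)$ is uniquely of the form $ta+(1-t)b$, where $a$ lies in the face on which $f=1$ and $b$ in the face on which $f=0$. These segments give a bi-Lipschitz identification
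$$\{\tfrac14\le f\le\tfrac34\}\cong\partial N\times[\tfrac14,\tfrac34].$$
The vector field $\xi=a-b$ is Lipschitz near this region, and $df(\xi)=1$ almost everywhere.

Mollify $f$ at a small fixed scale in the flat metric. The resulting function $\tilde f$ satisfies $|\tilde f-f|<\frac18$ and $d\tilde f(\xi)\ge\frac12$ on this region. So $\{\tilde f=\frac12\}$ is a smooth hypersurface and a Lipschitz graph over $\partial N$. It bounds a smooth manifold $N'$ that is bi-Lipschitz homeomorphic to $N$.

Deform the metric of $N'$ to a product in a normal collar of fixed width, and attach $\partial N'\times[0,\infty)$. Since there are finitely many compact local models, the resulting manifold $V'$ is complete, has bounded geometry, and is bi-Lipschitz homeomorphic to $V$. Hence it is invisible.

*Conclusion.* The Laplacian of $V'\times\mathbb R^{n-7}$ is $\Delta\otimes1+1\otimes\Delta$, so this product is invisible too. By Stallings [St], a product of two contractible open smooth manifolds of positive dimension, with total dimension $n\ge5$, is diffeomorphic to $\mathbb R^n$. ∎

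**Proof of Theorem C(2).** Let $X$ be the triangulated universal cover. It is noncompact because $\Delta_0$ is invertible, so $H_4(X)=0$. Lemma 1(a) gives (D). Since $\ell^2H^2=0$, every finitely supported integral 2-cocycle has an $\ell^2$ primitive. Proposition 2 and Poincaré duality now give
$$H_3(X;\mathbb Z)\cong H^1_c(X;\mathbb Z)=0,\qquad H_2(X;\mathbb Z)\cong H^2_c(X;\mathbb Z)=0.$$
So $X$ is contractible. ∎

**Proof of Theorem C(3).** Let $Y$ be a finite 3-complex with invisible universal cover [FW]. Let $N_2$ be a smooth regular neighbourhood of its 2-skeleton in $\mathbb R^6$. The inclusion $\partial N_2\to N_2$ is 3-connected. By general position, the attaching maps of the 3-cells are represented by disjoint embedded 2-spheres in the 5-manifold $\partial N_2$. Their normal bundles have rank 3 and are stably trivial, hence trivial.

Attaching 3-handles gives a compact oriented 6-manifold $N\simeq Y$. The dual handles have index at least 3, so $\partial N$ is connected and $\pi_1\partial N\cong\pi_1N$. Apply Lemma 6 to the universal cover of $N$. ∎

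## 6. Proof of Theorem D

Let $K$ be a finite simplicial 2-complex with $\pi_1K=G$, and let $X$ be its universal cover. Regard $\Delta_1$ as an element of $M_n(\mathbb ZG)$.

By property (T), $H^1(G,\rho)=0$, and hence $\ker\rho(\Delta_1)=0$, for every unitary representation $\rho$. It follows that $\Delta_1$ is invertible in $M_n(C^*G)$; compare [BS1]. Indeed, otherwise some state would vanish on $\Delta_1$, and its GNS vector would lie in such a kernel. The criterion of [BN, §2] then gives
$$\Delta_1=\varepsilon I+\sum_j x_j^*x_j,\qquad \varepsilon>0,\quad x_j\in M_n(\mathbb QG).$$
So $\Delta_1\ge\varepsilon$ on every cover of $K$. In particular, $X$ satisfies (D).

Choose a decreasing sequence of finite-index normal subgroups $G_i$ with trivial intersection, and put $K_i=X/G_i$. Summation over fibres defines cochain maps $\pi_i:C^*_c(X)\to C^*(K_i)$, and hence a homomorphism
$$\Phi:H^2_c(X;\mathbb Z)\longrightarrow\prod_i\big(H^2(K_i;\mathbb Z)/\text{torsion}\big).$$

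We claim that $\Phi$ is injective. Suppose $\Phi[c]=0$. Then $\pi_ic=d\alpha_i$ for real cochains $\alpha_i$, which we choose orthogonal to $\ker d$. Thus $d^*\alpha_i=0$, and
$$\varepsilon\|\alpha_i\|_2^2\le\|\pi_ic\|_2^2\le\|c\|_1^2 .$$
Pull the $\alpha_i$ back to $X$ and pass to a subsequence converging pointwise to a cochain $\alpha$. Every finite subcomplex of $X$ embeds in $K_i$ for large $i$. Therefore $\|\alpha\|_2^2\le\|c\|_1^2/\varepsilon$ and $d\alpha=c$. By Proposition 2(b), $[c]=0$.

So $H^2_c(X;\mathbb Z)$ is a countable subgroup of $\mathbb Z^{\mathbb N}$, and every such group is free abelian by Specker's theorem [Sp]. Finally, $H^2(G;\mathbb ZG)$ is a subgroup of $H^2(K;\mathbb ZG)=H^2_c(X;\mathbb Z)$. ∎
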